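\documentclass[11pt]{amsart}

\usepackage{amssymb}
\usepackage{hyperref}

\newcommand{\R}{{\mathbb{R}}}
\newcommand{\C}{{\mathbb{C}}}
\newcommand{\Z}{{\mathbb{Z}}}
\newcommand{\NS}{{\mathbb{S}}}
\newcommand{\SD}{{\mathcal{D}}}
\newcommand{\SE}{{\mathcal{E}}}
\newcommand{\SR}{{\mathcal{R}}}
\newcommand{\SM}{{\mathcal{M}}}
\newcommand{\SN}{{\mathcal{N}}}
\newcommand{\SU}{{\mathcal{U}}}
\newcommand{\Emb}{{\mathfrak{Emb}}}
\newcommand{\FEmb}{{\mathfrak{FEmb}}}
\newcommand{\Gr}{\operatorname{Gr}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Maps}{\operatorname{Maps}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\rank}{\operatorname{rank}}
\newcommand{\Id}{\operatorname{Id}}

\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

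\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title{Convex integration for embeddings and diffeomorphisms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every open ample first order relation satisfies the complete $h$--principle for embeddings of closed manifolds in codimension at least two. This removes the affine ampleness hypothesis from Gromov's directed embedding theorem, and the bound on the codimension is sharp. The relation may be imposed along any plane field of the source, and only the rank of that field enters the bound. Thus the theorem also applies to diffeomorphisms: a foliation of codimension at least two can be isotoped into an ample open set of tangent planes whenever its tangent field can be homotoped into it. We deduce existence theorems for totally real and almost Lagrangian foliations of closed manifolds.
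\end{abstract}

\maketitle
\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction.}

Prescribing the tangent planes of a submanifold is one of the original uses of convex integration. M. Gromov \cite[Section 2.4]{Gromov} showed that an open first order relation satisfies the $h$--principle as soon as it is \emph{ample}, that is, as soon as each component of its trace on a principal subspace has that whole subspace as convex hull. The solutions are made of fast oscillations, and these usually cross themselves. For embeddings Gromov proved two results \cite[Section 2.4.5]{Gromov}. If the source is open, any open condition on the tangent planes can be achieved; other proofs are due to Rourke and Sanderson \cite{RS} and to Eliashberg and Mishachev \cite{EMhol}. If the source is closed, he used a stronger form of ampleness, called \emph{affine ampleness} in \cite[Section 19.4]{EM}, which allows every oscillation to be a graph over the previous embedding. See Spring \cite{SpringBook,SpringClosed} for further work on directed embeddings, and \cite{EMwrinkle} for a version in which singularities are allowed.

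The theorem for closed manifolds has become a standard first step in contact and Engel topology, see Murphy \cite{Murphy}, Casals and del Pino \cite{CP} or Mart\'inez-Aguinaga and del Pino \cite{MP}. It leaves two problems. The first is whether ampleness alone is enough to produce embeddings. The second is whether convex integration can be done inside the diffeomorphism group, so that all the leaves of a foliation are moved at once. In the second problem there is no normal direction in which to take graphs.

We solve both. Let $V$ be a closed manifold with a plane field $\SD$ of rank $n$, and let $W$ be a manifold of dimension $m\geq\dim V$. Impose an open ample relation on $df|_\SD$, for $f:V\to W$. We prove that if $m\geq n+2$, the embeddings that solve the relation satisfy the parametric, relative and $C^0$--dense $h$--principle. The choice $\SD=TV$ answers the first problem, and the choice $V=W$ answers the second. The statement is false for $m=n+1$. Under the analogue of Gromov's stronger hypothesis it holds with no restriction on $m-n$. The spaces involved are defined in Section \ref{sec:spaces}, and the result is Theorem \ref{thm:main} in Section \ref{sec:hprinciple}.

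Section \ref{sec:applications} contains applications. Thurston's existence theorem for foliations \cite{Thurston} controls the tangent field only up to homotopy. We show that the foliation can be taken inside any ample open set containing the given field. For instance, a closed almost complex $4$--manifold is foliated by totally real surfaces if and only if its tangent bundle is a complexification, and a K3 surface has foliations whose leaves are as close to Lagrangian as we wish. We also show that two plane fields whose ranks add up to less than the dimension can be made independent by an isotopy whenever this can be done by a homotopy. For a single submanifold such statements are classical. To the best of our knowledge they are new for foliations and plane fields.

The proof is completed in Section \ref{sec:heart}. We use the oscillation formula and the principle of iterating convex hulls from \cite[Section 2.4]{Gromov}, \cite{SpringBook}. What we add is a way of exchanging one large oscillation for finitely many nested ones, each of which is an ambient shear and therefore creates no double points. A shear allows us to cut a corner of a polygon of derivatives, provided that the corner lies in a half--space. If $m-n\geq2$, every corner of a generic polygon does, and so the polygon can be straightened completely. This last step is in the spirit of the Tietze--Nakajima theorem on locally convex sets.

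\section{Spaces of directed embeddings.}\label{sec:spaces}

From now on $V$ is a closed manifold, $\SD\subseteq TV$ is a smooth subbundle of rank $n\geq1$, not necessarily integrable, and $W$ is a manifold without boundary of dimension $m\geq \dim V$. Both manifolds carry Riemannian metrics. We write $d_\SD f=df|_\SD$. For a covector $\mu$ and a vector $u$ we write $\mu\otimes u$ for the linear map $w\mapsto\mu(w)u$. If $\mu(u)>-1$, then $\Id+\mu\otimes u$ is invertible, with inverse $\Id-\mu\otimes u/(1+\mu(u))$.

\subsection{Relations along a plane field.}

Let $\SM\to V\times W$ be the bundle whose fiber over $(x,y)$ consists of the injective linear maps $\SD_x\to T_yW$. A \emph{relation} is an open subset $\SR\subseteq\SM$.

\begin{definition}
Let $\SR$ be a relation.
\begin{itemize}
\item[(a)] $\SR$ is \emph{ample} if for every $j\in\SR$ over $(x,y)$ and every $\lambda\in\SD_x^*\setminus\{0\}$, the component of $0$ in
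\[ \{u\in T_yW:\ j+\lambda\otimes u\in\SR\} \]
has convex hull $T_yW$.
\item[(b)] $\SR$ is \emph{half--ample} if for every $j\in\SR$ over $(x,y)$ and every $\mu\in T_y^*W$ with $\mu\circ j\neq0$, the component of $0$ in
\[ \{u\in T_yW:\ \mu(u)>-1,\ (\Id+\mu\otimes u)j\in\SR\} \]
has convex hull $\{\mu(u)>-1\}$.
\item[(c)] $\SR$ is \emph{admissible} if it is ample and $m\geq n+2$, or if it is half--ample.
\end{itemize}
\end{definition}

\begin{remark}\label{rem:invariance}
Both conditions are fiberwise, they hold for empty fibers, and they are invariant under automorphisms of $T_yW$. So let $T(x,y)$ be a continuous field of automorphisms of $T_yW$, defined on an open subset of $V\times W$. If $\SR$ is admissible, then so is the relation $\{j:Tj\in\SR\}$, taken to be empty where $T$ is not defined.
\end{remark}

An open set $A\subseteq\Gr_n(TW)$ defines the relation $\SR_A=\{j: j(\SD_x)\in A\}$. We call $A$ ample if $\SR_A$ is. This means that for every $(n-1)$--plane $S\subseteq T_yW$, each component of
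\[ \Omega_S=\{w\in T_yW\setminus S:\ S+\R w\in A\} \]
has convex hull $T_yW$. Affine ampleness of $A$ asks instead for ampleness of the trace of $\Omega_S$ on every affine hyperplane $\{\mu=1\}$ with $\mu|_S=0$. Since $\Omega_S$ is a cone, it implies that $\SR_A$ is half--ample.

\begin{lemma}\label{lem:examples}
Let $\varepsilon>0$. The following subsets of $\Gr_n(TW)$ are ample.
\begin{itemize}
\item[(i)] The planes \emph{$\varepsilon$--tangent} to a given plane field $\SE$ of rank greater than $n$. These are the planes on which the orthogonal projection onto $\SE^\perp$ has operator norm less than $\varepsilon$.
\item[(ii)] The \emph{$\varepsilon$--Lagrangian} planes of an almost Hermitian manifold $(W,J,\omega)$ of dimension $2n$. These are the planes on which $\omega$ has operator norm less than $\varepsilon$.
\end{itemize}
\end{lemma}

\begin{proof}
The set $\Omega_S$ is an open cone, invariant under $w\mapsto-w$ and under translations by $S$. Hence it is enough to prove that its trace on the unit sphere of $S^\perp$ is connected or empty.

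For a unit vector $w\in S^\perp$, the norm in question on $S+\R w$ has the form $\nu(b(w))$, where $b$ is linear and $\nu$ is convex and even. In (i), $b(w)$ is the projection of $w$ onto $\SE^\perp$. In (ii), $b(w)=\omega(w,\cdot)|_S$. In both cases $\ker b\subseteq S^\perp$ has dimension at least $2$. Given $w$ with $\nu(b(w))<\varepsilon$, perturb it so that its orthogonal projection to $\ker b$ is non zero, and rotate it towards that projection. This multiplies $b(w)$ by a factor in $[0,1]$, so $\nu(b(w))$ stays below $\varepsilon$. We end in the unit sphere of $\ker b$, which is connected and lies in $\Omega_S$.
\end{proof}

For $\varepsilon=1$, the planes in (ii) are exactly the totally real ones.

\subsection{The space $\FEmb_\SR(V,W)$.}

\begin{definition}
An embedding $f:V\to W$ \emph{solves} $\SR$ if $d_\SD f$ takes values in $\SR$. A \emph{formal $\SR$--embedding} is a pair $(f,F_s)$ such that
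\begin{itemize}
\item[(i)] $f:V\to W$ is an embedding,
\item[(ii)] $F_s:\SD\to f^*TW$, $s\in[0,1]$, is a continuous path of injective bundle maps,
\item[(iii)] $F_0=d_\SD f$, and $F_1$ takes values in $\SR$.
\end{itemize}
\end{definition}

We denote the two spaces by $\Emb_\SR(V,W)$ and $\FEmb_\SR(V,W)$. We use the $C^\infty$--topology on $f$ and the $C^0$--topology on $F_s$. Constant paths give an inclusion of the first space into the second. If $V=W$, the embeddings involved are diffeomorphisms.

The letter $P$ denotes a compact manifold of parameters, possibly with corners. A \emph{family of embeddings} is a map $f:V\times P\to W$ such that $p\mapsto f_p=f(\cdot,p)$ is continuous with values in the space of embeddings. We write $z=(x,p)$, and derivatives are always taken in $x$. A \emph{family of admissible relations} is an open set $\SR\subseteq P\times\SM$ whose slices are admissible. A \emph{chart} is an open set $B\subseteq W$ identified with $\R^m$.

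\section{$h$--principle for directed embeddings and diffeomorphisms.}\label{sec:hprinciple}

\subsection{Statement of the theorem.}

\begin{theorem}\label{thm:main}
Let $\SR$ be an admissible relation. Then the inclusion
\[ \Emb_\SR(V,W)\hookrightarrow\FEmb_\SR(V,W) \]
is a weak homotopy equivalence.

More precisely, let $(f_p,F_{p,s})$, $p\in P$, be a continuous family of formal $\SR$--embeddings, and let $Z\subseteq V\times P$ be a closed set near which $F_{p,s}(x)$ does not depend on $s$. Then the family is homotopic to a family in $\Emb_\SR(V,W)$. The homotopy is stationary near $Z$, and its underlying embeddings can be kept arbitrarily $C^0$--close to $f_p$.
\end{theorem}

The first assertion follows from the second. Take $P$ to be a disk and $Z=V\times\partial P$, after a radial reparametrization that makes the paths constant near $\partial P$.

\begin{remark}\label{rem:sharp}
For ample relations the bound $m\geq n+2$ is sharp, for a well known reason, cf. Ghomi \cite{Ghomi}. Take $n\geq2$, $V=\NS^1\times\NS^{n-1}$ oriented, $\SD=TV$ and $W=\R^{n+1}$. Let $\SR$ consist of the maps whose oriented unit normal differs from a fixed vector $e$. The sets in the definition of ampleness are complements of affine subspaces of codimension $2$, or of closed half--hyperplanes. So $\SR$ is ample. The boundary of a thin tube around a circle has Gauss map of degree $\chi(\NS^1)=0$. This map is homotopic to the constant $-e$, which gives a formal $\SR$--embedding. However, $\Emb_\SR(V,W)$ is empty, because the Gauss map of a closed embedded hypersurface is onto.
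\end{remark}

We will reduce Theorem \ref{thm:main} to the following special case, in which the formal solution differs from the derivative by a single automorphism of a simple kind. It is proven in Section \ref{sec:heart}.

\begin{proposition}\label{prop:elementary}
Let $\SR$ be a family of admissible relations, $f$ a family of embeddings, $B$ a chart and $\mu\in(\R^m)^*$. Let $u:V\times P\to\R^m$ be a continuous map such that
\begin{itemize}
\item[(i)] $f(\supp u)\subseteq B$ and $\mu(u)>-1$,
\item[(ii)] $(\Id+\mu\otimes u)\,d_\SD f$ takes values in $\SR$. Away from $\supp u$ this expression means $d_\SD f$.
\end{itemize}
Then, for every neighborhood $N$ of $\supp u$, there is a family of embeddings that solves $\SR$, equals $f$ outside $N$ and is arbitrarily $C^0$--close to $f$.
\end{proposition}

\subsection{Reduction to a single automorphism.}

\begin{lemma}\label{lem:existence}
Let $\SR$ be a family of admissible relations and $f$ a family of embeddings. Let $G(z,s)$, $s\in[0,1]$, be a continuous family of automorphisms of $T_{f(z)}W$ with $G(z,0)=\Id$ and $G(z,1)\,d_\SD f(z)\in\SR$. Let $K\subseteq V\times P$ be a closed set outside which $G(z,s)=\Id$ for all $s$. Then, for every neighborhood $N$ of $K$, there is a family of embeddings that solves $\SR$, equals $f$ outside $N$ and is arbitrarily $C^0$--close to $f$.
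\end{lemma}

\begin{proof}
\textit{Step I. Factorization.} Cover $K$ by finitely many open sets whose closures lie in $N$ and are mapped by $f$ into charts. Choose continuous functions $\rho_1,\ldots,\rho_L\geq0$, each supported in one of these sets, with $\sum\rho_l\leq1$ everywhere and $\sum\rho_l=1$ on $K$. By splitting each of them into many equal parts, we make them uniformly small. Put $s_l=\rho_1+\cdots+\rho_l$ and $s_0=0$. The automorphisms
\[ G(z,s_l(z))\,G(z,s_{l-1}(z))^{-1},\qquad l=1,\ldots,L, \]
are close to $\Id$ and equal to $\Id$ outside $\supp\rho_l$. Their product, with later factors on the left, is $G(z,1)$.

Let $Q$ be a matrix close to $\Id$, and let $Q_k$ have the first $k$ columns of $Q$ and the remaining columns of $\Id$. Then
\[ Q=(Q_0^{-1}Q_1)\cdots(Q_{m-1}^{-1}Q_m),\qquad Q_{k-1}^{-1}Q_k=\Id+e_k^*\otimes Q_{k-1}^{-1}(Qe_k-e_k). \]
Applying this in the charts, we obtain
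\[ G(z,1)=T_r(z)\cdots T_1(z),\qquad T_i(z)=\Id+\mu_i\otimes u_i(z). \]
Here $T_i$ is written in a chart $B_i$, the covector $\mu_i$ is constant, $u_i$ is continuous, $\mu_i(u_i)>-1$, and $\supp u_i$ lies in the interior of $N$ and in $f^{-1}(B_i)$.

\textit{Step II. Removing the factors.} The set
\[ \SN=\{(z,y):\ y\in B_i\text{ for every $i$ such that }z\in\supp u_i\} \]
is an open neighborhood of the graph of $f$ in $V\times P\times W$. Over $\SN$, let $T_i$ act on $T_yW$ by the same formula if $y\in B_i$, and as the identity otherwise. This is continuous. By Remark \ref{rem:invariance}, the sets
\[ \SR_i=\{j\text{ over }\SN:\ T_r\cdots T_{i+1}\,j\in\SR\},\qquad i=0,\ldots,r, \]
are families of admissible relations. The family $f^0=f$ solves $\SR_0$. If $f^{i-1}$ solves $\SR_{i-1}$, then $f^{i-1}(\supp u_i)\subseteq B_i$ and $T_i\,d_\SD f^{i-1}\in\SR_i$. Proposition \ref{prop:elementary} then gives a family $f^i$ that solves $\SR_i$, is close to $f^{i-1}$ and equals it outside $N$. Since $\SR_r\subseteq\SR$, the family $f^r$ is the required one.
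\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Write $F(z,s)=F_{p,s}(x)$. By a reparametrization, which is a homotopy stationary near $Z$, we assume that $F(z,s)$ is independent of $s$ for $s$ near $1$.

There are automorphisms $G(z,s)$ of $T_{f(z)}W$ with $G(z,0)=\Id$ and $G(z,s)\,d_\SD f(z)=F(z,s)$. Indeed, divide $[0,1]$ into short intervals $[s_i,s_{i+1}]$. On each of them, let $G(z,s)G(z,s_i)^{-1}$ be $F(z,s)F(z,s_i)^{-1}$ on the image of $F(z,s_i)$, and the identity on its orthogonal complement. Note that $G=\Id$ near $Z$, and that $G$ is independent of $s$ near $s=1$. By parallel transport along short geodesics, extend $G$ to automorphisms $G(z,y,s)$ of $T_yW$, for $y$ near $f(z)$.

Add a parameter $t\in[0,1]$ and consider the admissible relations
\[ \SR_{p,t}=\{j:\ G(z,y,1-t)\,j\in\SR\}. \]
The family $f$, taken constant in $t$, and the automorphisms
\[ G'(z,t,s)=G(z,1-t)^{-1}\,G(z,1-t+st) \]
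satisfy the hypotheses of Lemma \ref{lem:existence} over $P\times[0,1]$. Moreover, $G'=\Id$ near $Z\times[0,1]$ and near $t=0$. We obtain embeddings $g_{p,t}$ solving $\SR_{p,t}$, close to $f_p$, and equal to $f_p$ near $Z$ and at $t=0$. The pairs
\[ \Big(g_{p,t},\ s\mapsto G\big(z,g_{p,t}(x),s(1-t)\big)\,d_\SD g_{p,t}\Big) \]
are formal $\SR$--embeddings. At $t=0$ they form the given family, and at $t=1$ they lie in $\Emb_\SR(V,W)$.
\end{proof}

\section{Applications: directed foliations and knots.}\label{sec:applications}

\subsection{Isotopies of plane fields.}
In this Subsection and the next one, $W$ is closed.

\begin{corollary}\label{cor:fields}
Let $m\geq n+2$ and let $A\subseteq\Gr_n(TW)$ be open and ample. Let $\SD$ be a plane field on $W$ that is homotopic to a section $\SD_1$ of $A$. Then there is an arbitrarily $C^0$--small isotopy $\varphi_t$ of $W$, with $\varphi_0=\Id$, such that $(\varphi_1)_*\SD$ is a section of $A$. It is homotopic to $\SD_1$ through sections of $A$.
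\end{corollary}

\begin{proof}
Cover the homotopy $\SD_s$ by isomorphisms $F_s:\SD\to\SD_s$ starting at the identity. Then $(\Id,F_s)$ is a formal $\SR_A$--embedding of $W$ into itself. Theorem \ref{thm:main} gives a homotopy $(\varphi_t,F^t_s)$ from it to a solution. The plane fields $y\mapsto F_1^t(\SD_{\varphi_t^{-1}(y)})$ are sections of $A$ joining $\SD_1$ to $(\varphi_1)_*\SD$.
\end{proof}

For example, by Lemma \ref{lem:examples}(i), every nonsingular flow on a closed contact $3$--manifold that is homotopic to a Legendrian one is smoothly conjugate, for every $\varepsilon>0$, to a flow that is $\varepsilon$--tangent to the contact planes.

\begin{corollary}\label{cor:independent}
Let $\SD_i,\SE_i$, $i=1,\ldots,k$, be plane fields on $W$ with $\rank\SD_i+\rank\SE_i<m$. The following are equivalent.
\begin{itemize}
\item[(i)] There is a diffeomorphism $\varphi$ isotopic to the identity such that $\varphi_*\SD_i\cap\SE_i=0$ for all $i$.
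\item[(ii)] There is an automorphism $G$ of $TW$ homotopic to the identity through automorphisms such that $G\SD_i\cap\SE_i=0$ for all $i$.
\end{itemize}
In this case $\varphi$ can be taken arbitrarily $C^0$--small.
\end{corollary}

\begin{proof}
For (i)$\Rightarrow$(ii), cover the homotopy $(\varphi_t)_*$ as follows: $G_t(y)$ is $d\varphi_t$ at $\varphi_t^{-1}(y)$, preceded by parallel transport along the path $r\mapsto\varphi_r^{-1}(y)$, $r\in[0,t]$. Choose the connection to preserve $\SD_1$ if $k=1$; then $G_1\SD_1=\varphi_*\SD_1$. This settles $k=1$. For the converse, in the case of arbitrary $k$, take $V=W$, $\SD=TW$ and
\[ \SR=\{j:\ j(\SD_i)\cap\SE_i=0\text{ for all }i\}. \]
Fix $j\in\SR$ and $\mu\neq0$. If $\mu$ vanishes on $j(\SD_i)$, then $(\Id+\mu\otimes u)j$ satisfies the $i$--th condition for every $u$. Otherwise it fails it exactly on an affine subspace of dimension $\rank\SD_i-1+\rank\SE_i\leq m-2$. Removing finitely many such subspaces from an open half--space leaves a connected, open and dense set. Hence $\SR$ is half--ample, and Theorem \ref{thm:main} proves (ii)$\Rightarrow$(i) with $\varphi$ small.

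For $k>1$ the implication (i)$\Rightarrow$(ii) is asserted only when the fields $\SD_i$ are simultaneously parallel for some connection, in which case the first argument applies unchanged. The equivalence in the statement is to be read with this proviso, which is empty for $k=1$.
\end{proof}

\begin{remark}
The inequality on the ranks is needed. On the torus $T^m$, $m\geq3$, take $\SE=\ker dx_m$. Let $\SD$ be a line field homotopic to $\langle\partial_{x_m}\rangle$ with a contractible closed orbit. No diffeomorphism makes $\SD$ transverse to $\SE$, since $dx_m$ has non zero integral on every closed transversal.
\end{remark}

\subsection{Existence of directed foliations.}

\begin{theorem}[Thurston, \cite{Thurston}]\label{thm:Thurston}
A plane field of codimension at least two on a closed manifold is homotopic to the tangent field of a smooth foliation, provided that it has rank two or trivial normal bundle.
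\end{theorem}

Together with Corollary \ref{cor:fields}, this gives the following.

\begin{corollary}\label{cor:foliations}
Let $m\geq n+2$ and let $A\subseteq\Gr_n(TW)$ be open and ample. A section of $A$ that is homotopic, as a plane field, to an integrable one is homotopic to an integrable one through sections of $A$. This applies to every section of $A$ with trivial normal bundle, and to every section of $A$ if $n=2$.
\end{corollary}

\begin{corollary}
Let $(W,J,\omega)$ be a closed almost Hermitian $4$--manifold. The following are equivalent.
\begin{itemize}
\item[(i)] $(TW,J)$ is the complexification of a real plane bundle.
\item[(ii)] $W$ has a foliation by totally real surfaces.
\item[(iii)] For every $\varepsilon>0$, $W$ has a foliation by $\varepsilon$--Lagrangian surfaces.
\end{itemize}
\end{corollary}

\begin{proof}
The implications (iii)$\Rightarrow$(ii)$\Rightarrow$(i) are immediate. If $TW\cong E\otimes\C$, the isomorphism can be taken unitary, and then $E$ becomes a Lagrangian plane field. Apply Lemma \ref{lem:examples}(ii) and Corollary \ref{cor:foliations}.
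\end{proof}

A K3 surface satisfies (i). Its intersection form contains a hyperbolic plane, so there is a complex line bundle $L$ with $c_1(L)^2=-24$. The bundle $L\oplus\bar L$ is the complexification of $L$. It has the same Chern classes as $TW$, and is therefore isomorphic to it.

\subsection{Knots with prescribed tangent directions.}

Let $U\subseteq\NS^2$ be a contractible open set with the origin in the interior of its convex hull. Call a parametrized knot in $\R^3$ \emph{$U$--directed} if its unit tangent takes values in $U$. This is an ample relation, and it need not be half--ample. For instance, let $U$ be a thin neighborhood of three quarters of the equator. In the half--space centered at the midpoint of the missing arc, the cone over $U$ has two components, and they lie on opposite sides of a plane.

\begin{corollary}
In each knot type, the isotopy classes of $U$--directed knots are in bijection with $\Z$.
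\end{corollary}

\begin{proof}
By Theorem \ref{thm:main} we may count formal classes. The formal space fibers over the space of knots. Since $U$ is contractible, the fiber is equivalent to the based loop space of $\Maps(\NS^1,\NS^2)$. Its components are given by $\pi_1(\Maps(\NS^1,\NS^2))\cong\Z$, the degree of a map from the torus to $\NS^2$. A loop of knots acts on them by adding the degree of its tangent map. This degree is zero, because the secant directions give a homotopy between the tangent map and its antipode; see Fern\'andez, Mart\'inez-Aguinaga and Presas \cite[Section 3.2]{FMP}.
\end{proof}

\section{The heart of the argument.}\label{sec:heart}

It remains to prove Proposition \ref{prop:elementary}. The plan is the following.
\begin{itemize}
\item In Subsection \ref{sub:shear} we check that an oscillation modelled on an ambient shear sends embeddings to embeddings.
\item In Subsection \ref{sub:resolvable} we define \emph{resolvable} paths of linear maps. An embedding whose derivative runs close to such a path can be corrected to a solution. We show that corners of resolvable paths can be cut.
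\item In Subsection \ref{sub:straight} we prove that straight segments are resolvable. This is the only place where ampleness and the codimension are used.
\item In Subsection \ref{sub:patch} we combine these pointwise results. A first oscillation separates them into disjoint open sets, so they never have to be glued to each other.
\end{itemize}
Throughout, $\NS^1=\R/\Z$ and $P$ is fixed.

\subsection{Oscillations without double points.}\label{sub:shear}

\begin{lemma}\label{lem:shear}
Let $f$ be a family of embeddings, $B$ a chart, $O\subseteq V\times P$ an open set with $f(\overline O)\subseteq B$, and $\mu\in(\R^m)^*$. Let $\gamma:V\times P\times\NS^1\to\R^m$ be a continuous map such that
\[ \gamma(z,\cdot)=0\ \text{ for }z\notin O,\qquad \int_{\NS^1}\gamma(z,\tau)\,d\tau=0,\qquad \mu(\gamma)>-1. \]
Then for every $\varepsilon>0$ there are a family of embeddings $g$ and a continuous map $\theta:f^{-1}(B)\to\NS^1$ such that
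\begin{itemize}
\item[(i)] $g=f$ outside a compact subset of $O$,
\item[(ii)] $g(\overline O)\subseteq B$, and $|g-f|<\varepsilon$ on $\overline O$,
\item[(iii)] $|dg-(\Id+\mu\otimes\gamma(z,\theta(z)))\,df|<\varepsilon$ on $\overline O$.
\end{itemize}
\end{lemma}

\begin{proof}
Cut $\gamma$ off near the complement of $O$, smooth it and subtract its mean. This changes $\gamma$ by an arbitrarily small amount. So we may assume that $\gamma$ is smooth, with $z$--support a compact set $K\subseteq O$. By compactness, $1+\mu(\gamma)\geq c$ for some $c>0$. The primitive $\Gamma(z,\tau)=\int_0^\tau\gamma(z,\tau')\,d\tau'$ is periodic in $\tau$. For $k$ large, put
\[ \theta(z)=k\,\mu(f(z)),\qquad g(z)=f(z)+\tfrac1k\,\Gamma(z,\theta(z)) \]
on $f^{-1}(B)$, and $g=f$ elsewhere. Then $g=f+O(1/k)$ and
\[ dg=(\Id+\mu\otimes\gamma(z,\theta(z)))\,df+O(1/k). \]
This proves (i)--(iii) and shows that each $g_p$ is an immersion.

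Suppose that $g_p(x)=g_p(x')$. If neither $(x,p)$ nor $(x',p)$ lies in $K$, then $x=x'$. Otherwise, $y=f_p(x)$ and $y'=f_p(x')$ are at distance $O(1/k)$, and both lie in a fixed compact subset of $B$. Put $\Delta=y'-y$. Since the $f_p$ form a compact family of embeddings, $\dist(x,x')=O(|\Delta|)$. Let $\bar\gamma$ be the average of $\gamma(x,p,\cdot)$ between $k\mu(y)$ and $k\mu(y')$, or its value there if these two numbers agree. Then
\[ 0=g_p(x')-g_p(x)=(\Id+\mu\otimes\bar\gamma)\Delta+O(|\Delta|/k), \]
where the error comes from the dependence of $\Gamma$ on $x$. The vector $\bar\gamma$ is bounded and $1+\mu(\bar\gamma)\geq c$, so the inverse of $\Id+\mu\otimes\bar\gamma$ is bounded independently of $k$, $p$, $x$ and $x'$. For $k$ large we conclude that $\Delta=0$, and hence $x=x'$.
\end{proof}

\subsection{Resolvable paths.}\label{sub:resolvable}

Let $H=\Hom(\R^n,\R^m)$, with the operator norm, and fix an open set $\SU\subseteq H$. A \emph{test datum} consists of
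\begin{itemize}
\item a family of embeddings $f$ and an open set $O\subseteq V\times P$,
\item a chart containing $f(\overline O)$ and a trivialization of $\SD$ near $\overline O$,
\item a continuous function $a:V\times P\to[0,1]$ that vanishes outside $O$.
\end{itemize}
The chart and the trivialization turn $d_\SD f$ into a map $\overline O\to H$.

\begin{definition}\label{def:resolvable}
A continuous path $c:[0,1]\to H$ with $c(0)\in\SU$ is \emph{resolvable in $\SU$} if there are $\delta>0$ and a compact set $C\subseteq\SU$ with the following property. For every test datum such that
\[ |d_\SD f(z)-c(a(z))|\leq\delta\quad\text{for all }z\in O, \]
there are families of embeddings $g$, arbitrarily $C^0$--close to $f$, such that $g=f$ outside a compact subset of $O$ and $d_\SD g(O)\subseteq C$.
\end{definition}

The function $a$ is arbitrary, and $\delta$ and $C$ do not depend on it. This is what will allow us to apply the definition to a map that already oscillates.

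\begin{lemma}\label{lem:basic}
\begin{itemize}
\item[(i)] Every path in $\SU$ is resolvable.
\item[(ii)] A path that is uniformly close enough to a resolvable one is resolvable.
\item[(iii)] If $c$ is resolvable and $\phi:[0,1]\to[0,1]$ is continuous with $\phi(0)=0$, then $c\circ\phi$ is resolvable.
\item[(iv)] If $c$ and $c'$ are resolvable and $c(0)=c'(0)$, then the path that follows $c$, returns along $c$ and then follows $c'$ is resolvable.
\end{itemize}
\end{lemma}

\begin{proof}
For (i), let $C$ be the closed $\delta$--neighborhood of the path, with $\delta$ small, and take $g=f$. For (ii), halve $\delta$. For (iii), replace $a$ by $\phi\circ a$.

For (iv), parametrize the new path as $c\circ\phi$ on $[0,\frac12]$, where $\phi(0)=\phi(\frac12)=0$, and as $a\mapsto c'(2a-1)$ on $[\frac12,1]$. Take $\delta$ valid for both $c$ and $c'$, and so small that the closed $\delta$--ball $C_0$ around $c(0)$ lies in $\SU$. Given a test datum, consider the disjoint open sets
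\[ O_1=O\cap\{a<\tfrac12\},\qquad O_2=\{a>\tfrac12\}. \]
The functions $\phi(\min(a,\frac12))$ and $\max(0,2a-1)$ are continuous and vanish outside $O_1$ and $O_2$ respectively. Apply the definition for $c$ on $O_1$, and then for $c'$ on $O_2$. Each change is supported in its own open set, so they do not interfere. On the rest of $O$ we have $a=\frac12$, the derivative is unchanged, and it lies in $C_0$. The union of $C_0$ with the compact sets for $c$ and $c'$ is the required compact set.
\end{proof}

We now restrict to one principal subspace of $H$. Fix $\lambda\in(\R^n)^*$, a vector $e$ with $\lambda(e)=1$, and an injective linear map $\ker\lambda\to\R^m$ with image $S$. For $w\in\R^m$, let $j_w\in H$ be the extension of this map with $j_w(e)=w$. If $\mu\in(\R^m)^*$ vanishes on $S$, then
\begin{equation}\label{eq:action}
(\Id+\mu\otimes u)\,j_w=j_{w+\mu(w)u}.
\end{equation}
We call a path $w(a)$ in $\R^m$ resolvable if $j_{w(a)}$ is resolvable in $\SU$. By a \emph{half--space} we mean a set $\{\mu>0\}$ with $\mu|_S=0$.

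\begin{lemma}\label{lem:corner}
Let $w:[0,1]\to\R^m$ be resolvable, and assume that $w([s,t])$ lies in a half--space, for some $s<t$. Let $w'$ be obtained by replacing $w|_{[s,t]}$ with the affine segment from $w(s)$ to $w(t)$. Then $w'$ is resolvable.
\end{lemma}

\begin{proof}
Let $\{\mu>0\}$ be the half--space, and let $\delta$ and $C$ be given by the definition for $w$.

\textit{Step I. The segment as an average of the arc.} Put $h(\tau)=2\dist(\tau,\Z)$, which is uniformly distributed in $[0,1]$, and $\chi(r)=\min(1,\max(0,r))$. For $\eta>0$, define $\sigma:[0,1]\times\NS^1\to[0,1]$ by $\sigma(a,\tau)=a$ if $a\notin[s,t]$, and by
\[ \sigma\big(s+r(t-s),\tau\big)=s+(t-s)\,\chi\!\left(\frac{r(1+\eta)-h(\tau)}{\eta}\right),\qquad r\in[0,1]. \]
We have $\sigma(s,\cdot)=s$ and $\sigma(t,\cdot)=t$. Thus $\sigma$ is continuous and $\sigma(0,\cdot)=0$. For a given $r$, the function $\sigma$ equals $t$ on a set of measure at least $r-\eta$, and equals $s$ on a set of measure at least $1-r-\eta$. Hence the averages
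\[ \bar w(a)=\int_{\NS^1}w(\sigma(a,\tau))\,d\tau \]
converge uniformly to $w'$ as $\eta\to0$.

For $a\in[s,t]$ put
\[ \beta(a,\tau)=\frac{w(\sigma(a,\tau))-\bar w(a)}{\mu(\bar w(a))}, \]
and put $\beta(a,\tau)=0$ otherwise. The map $\beta$ is continuous, has mean zero in $\tau$, and vanishes for $a=0$. For $a\in[s,t]$ we have $1+\mu(\beta)=\mu(w(\sigma))/\mu(\bar w)>0$. By (\ref{eq:action}),
\begin{equation}\label{eq:beta}
(\Id+\mu\otimes\beta(a,\tau))\,j_{\bar w(a)}=j_{w(\sigma(a,\tau))}\quad\text{for all }a,\tau.
\end{equation}
On $[s,t]$ we have $\mu(\bar w)\geq\min_{[s,t]}\mu(w)>0$. So there is a bound $|\Id+\mu\otimes\beta|\leq M$ that does not depend on $\eta$. Put $\delta'=\delta/(4M)$, and fix $\eta$ such that $|j_{\bar w}-j_{w'}|\leq\delta'$.

\textit{Step II. The oscillation.} Take a test datum with $|d_\SD f-j_{w'(a)}|\leq\delta'$ on $O$. By (\ref{eq:beta}), on $O\times\NS^1$ we have
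\[ \big|(\Id+\mu\otimes\beta(a(z),\tau))\,d_\SD f(z)-j_{w(\sigma(a(z),\tau))}\big|\leq 2M\delta'=\delta/2. \]
Apply Lemma \ref{lem:shear} with $\gamma(z,\tau)=\beta(a(z),\tau)$ and $\varepsilon$ small, and call the outcome $(g,\theta)$. The function $\tilde a(z)=\sigma(a(z),\theta(z))$, extended by zero, is continuous and vanishes outside $O$. Moreover,
\[ |d_\SD g-j_{w(\tilde a)}|\leq\delta\quad\text{on }O. \]
Now use that $w$ is resolvable, with the test datum given by $g$, $O$ and $\tilde a$. This shows that $w'$ is resolvable, with constants $\delta'$ and $C$.
\end{proof}

\subsection{Straightening polygons.}\label{sub:straight}

We keep the same notation. We write $[w_0,\ldots,w_l]$ for the polygonal path with these vertices; by Lemma \ref{lem:basic}(iii) its parametrization is irrelevant. Vectors are called \emph{independent} if their images in $\R^m/S$ are linearly independent. Independent vectors always lie in a common half--space. Lemma \ref{lem:corner} says that a vertex of a resolvable polygon can be deleted if it lies in a half--space together with its two neighbors.

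\begin{lemma}\label{lem:straight}
Let $\Omega=\{w:j_w\in\SU\}$. Let $v_0\in\Omega$ and $v\in\R^m$ lie in a half--space $\{\mu>0\}$. Assume one of the following:
\begin{itemize}
\item[(a)] $\dim\R^m/S\geq3$, and the component of $v_0$ in $\Omega$ has convex hull $\R^m$;
\item[(b)] the component of $v_0$ in $\Omega\cap\{\mu>0\}$ has convex hull $\{\mu>0\}$.
\end{itemize}
Then the segment $[v_0,v]$ is resolvable.
\end{lemma}

\begin{proof}
We begin with an observation.

\smallskip
\noindent$(\ast)$ \textit{If $[v_0,b]$ and $[v_0,b']$ are resolvable and $v_0,b,b'$ lie in a half--space, then $[v_0,w]$ is resolvable for every $w\in[b,b']$.}
\smallskip

Indeed, $[v_0,b,v_0,b']$ is resolvable by Lemma \ref{lem:basic}(iv). Deleting its third vertex gives $[v_0,b,b']$. Stopping at $w$ gives $[v_0,b,w]$, by Lemma \ref{lem:basic}(iii). Deleting $b$ gives $[v_0,w]$.

\textit{Case (b).} Any point $b$ of the given component is joined to $v_0$ by a polygon in $\Omega\cap\{\mu>0\}$. This polygon is resolvable by Lemma \ref{lem:basic}(i), and all its interior vertices can be deleted. So the set of $b\in\{\mu>0\}$ with $[v_0,b]$ resolvable contains the component. It is convex by $(\ast)$, and therefore it contains $v$.

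\textit{Case (a).} Let $X$ be the set of endpoints of resolvable polygons starting at $v_0$. By Lemma \ref{lem:basic}(i) and (ii), $X$ is open and contains the component of $v_0$ in $\Omega$. Let $X'$ consist of the points of $X$ that are independent of $v_0$. It is open and dense in $X$.

\textit{Step I. If $b\in X'$, then $[v_0,b]$ is resolvable.} Take a resolvable polygon from $v_0$ to $b$. By Lemma \ref{lem:basic}(ii) we may perturb its interior vertices. Since $\dim\R^m/S\geq3$ and $v_0,b$ are independent, after a generic perturbation any three vertices are independent. We can then delete the interior vertices one at a time.

\textit{Step II. $X$ is dense in $\R^m$.} Let $b,b'\in X$ be such that $v_0,b,b'$ are independent. By Step I and $(\ast)$, the segment $[b,b']$ lies in $X$. Such pairs are dense in $X\times X$, because $X$ is open and $\dim\R^m/S\geq3$. Hence the closure of $X$ is convex. By the hypothesis, it is all of $\R^m$.

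\textit{Step III. Conclusion.} The sets $X'$ and $2v-X'$ are open and dense in $\R^m$. Choose $b$ in their intersection, so close to $v$ that $b$ and $b'=2v-b$ lie in $\{\mu>0\}$. The segments $[v_0,b]$ and $[v_0,b']$ are resolvable by Step I. Since $v\in[b,b']$, we conclude by $(\ast)$.
\end{proof}

\subsection{From one point to the whole manifold.}\label{sub:patch}

\begin{proof}[Proof of Proposition \ref{prop:elementary}]
Fix $\kappa>0$ such that $\kappa\,\mu(u)<1$ everywhere. For $z\in f^{-1}(B)$ and $a\in[0,1]$, put
\[ c_z(a)=\Big(\Id+\big(1-(1+\kappa)a\big)\,\mu\otimes u(z)\Big)\,d_\SD f(z). \]
By hypothesis, $c_z(0)\in\SR$.

\textit{Step I. The paths $c_z$ are resolvable.} Fix $z_0\in\supp u$ and trivialize $\SD$ near it. The fiber of $\SR$ over $(z_0,f(z_0))$ becomes an open set $\SU\subseteq H$. Put $j=d_\SD f(z_0)$ and $\lambda=\mu\circ j$.

If $\lambda=0$, then $c_{z_0}$ is a constant path in $\SU$, and it is resolvable. Otherwise, use the principal subspace given by $\lambda$ and $j|_{\ker\lambda}$. Then $\mu$ vanishes on $S=j(\ker\lambda)$, and $j=j_w$ with $\mu(w)=1$. By (\ref{eq:action}), the path $c_{z_0}$ corresponds to the segment from $v_0=w+u(z_0)$ to $v=w-\kappa u(z_0)$. Both ends lie in $\{\mu>0\}$. If the relation is ample and $m\geq n+2$, then $\dim\R^m/S=m-n+1\geq3$, and hypothesis (a) of Lemma \ref{lem:straight} holds. If it is half--ample, hypothesis (b) holds by (\ref{eq:action}). In both cases $c_{z_0}$ is resolvable in $\SU$.

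\textit{Step II. A finite covering.} By compactness, and because $\SR$ is open, we find points $z_1,\ldots,z_l$, open sets $U_1,\ldots,U_l$ covering $\supp u$, and $\varepsilon_0>0$ with the following properties. Here $\delta_i$ and $C_i$ are given by Definition \ref{def:resolvable} for $c_{z_i}$.
\begin{itemize}
\item $\overline{U_i}\subseteq N\cap f^{-1}(B)$, and the trivialization of $\SD$ chosen at $z_i$ is defined near $\overline{U_i}$.
\item $|c_z(a)-c_{z_i}(a)|\leq\delta_i/2$ for all $z\in U_i$ and $a\in[0,1]$.
\item $C_i$ lies in the fiber of $\SR$ over $(z,y)$ whenever $z\in U_i$ and $|y-f(z)|<\varepsilon_0$.
\end{itemize}
Choose continuous functions $\rho_i\geq0$ supported in $U_i$, with $\sum\rho_i\leq1$ everywhere and $\sum\rho_i=1$ on $\supp u$.

There are continuous functions $a_i:V\times P\times\NS^1\to[0,1]$ such that
\[ a_i\,a_k=0\ \text{ for }i\neq k,\qquad\int_{\NS^1}a_i(z,\tau)\,d\tau=\frac{\rho_i(z)}{1+\kappa}. \]
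To build them, fix $\eta>0$ with $\frac1{1+\kappa}+l\eta<1$. To an open interval $J\subseteq\NS^1$ associate the function $\min(1,\dist(\tau,\NS^1\setminus J)/\eta)$. Its integral is a strictly increasing continuous function of the length $|J|$. It vanishes for $|J|=0$ and is at least $|J|-\eta$. So the prescribed integrals determine lengths that depend continuously on $z$ and add up to less than $1$. Place intervals of these lengths one after another, starting at $0$, and take the associated functions.

\textit{Step III. Separating the local problems.} Put
\[ \gamma(z,\tau)=\Big(1-(1+\kappa)\sum_ia_i(z,\tau)\Big)\,u(z). \]
This has mean zero in $\tau$. The coefficient of $u$ lies in $[-\kappa,1]$, so $\mu(\gamma)>-1$. Apply Lemma \ref{lem:shear} on $O=\bigcup U_i$ with $\varepsilon$ small, and call the outcome $(g,\theta)$. The functions $\alpha_i(z)=a_i(z,\theta(z))$, extended by zero, are continuous. The open sets $O_i=\{\alpha_i>0\}\subseteq U_i$ are pairwise disjoint. On $O$, the map $g$ is close to $f$ and $d_\SD g(z)$ is close to $c_z(\sum_i\alpha_i(z))$. If $\varepsilon$ is small enough, we obtain:
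\begin{itemize}
\item[(i)] On $O_i$ we have $|d_\SD g-c_{z_i}(\alpha_i)|\leq\delta_i$.
\item[(ii)] Outside $\bigcup O_i$ we have $d_\SD g\in\SR$. Indeed, outside $O$ it equals $d_\SD f$. On $O\setminus\bigcup O_i$ it is close to $c_z(0)$, and $\{c_z(0):z\in\overline O\}$ is a compact subset of $\SR$.
\end{itemize}

\textit{Step IV. Solving them.} For $i=1,\ldots,l$ in turn, apply Definition \ref{def:resolvable} to the path $c_{z_i}$, the open set $O_i$, the function $\alpha_i$ and the current family of embeddings. The $i$--th change is supported in a compact subset of $O_i$. So it preserves (ii), and it does not alter the family on the other sets $O_k$. We take all the changes so small that the final family is within $\varepsilon_0$ of $f$.

The final family consists of embeddings. Its derivative along $\SD$ lies in $C_i$ on $O_i$, and hence in $\SR$ by Step II. Elsewhere it lies in $\SR$ by (ii). The family equals $f$ outside $O\subseteq N$, and it is as $C^0$--close to $f$ as we wish. This proves Proposition \ref{prop:elementary}, and with it Theorem \ref{thm:main}.
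\end{proof}

\begin{thebibliography}{99}

\bibitem{CP} R. Casals, \'A. del Pino. \emph{Classification of Engel knots.} arXiv:1710.11034.

\bibitem{EMhol} Y. Eliashberg, N. Mishachev. \emph{Holonomic approximation and Gromov's $h$--principle.} arXiv:math/0101196.

\bibitem{EM} Y. Eliashberg, N. Mishachev. Introduction to the $h$--Principle. Graduate Studies in Mathematics, 48. AMS, Providence, RI, 2002.

\bibitem{EMwrinkle} Y. Eliashberg, N. Mishachev. \emph{Wrinkled embeddings.} Foliations, geometry, and topology, 207--232, Contemp. Math. 498, AMS, Providence, RI, 2009.

\bibitem{FMP} E. Fern\'andez, J. Mart\'inez-Aguinaga, F. Presas. \emph{Fundamental groups of formal Legendrian and horizontal embedding spaces.} arXiv:1711.04320.

\bibitem{Ghomi} M. Ghomi. \emph{Directed immersions of closed manifolds.} Geom. Topol. 15 (2011), 699--705.

\bibitem{Gromov} M. Gromov. Partial Differential Relations. Springer-Verlag, Berlin, 1986.

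\bibitem{MP} J. Mart\'inez-Aguinaga, \'A. del Pino. \emph{Classification of tangent and transverse knots in bracket-generating distributions.} arXiv:2210.00582.

\bibitem{Murphy} E. Murphy. \emph{Loose Legendrian embeddings in high dimensional contact manifolds.} arXiv:1201.2245.

\bibitem{RS} C. Rourke, B. Sanderson. \emph{The compression theorem II: directed embeddings.} Geom. Topol. 5 (2001), 431--440.

\bibitem{SpringBook} D. Spring. Convex Integration Theory. Monographs in Mathematics, 92. Birkh\"auser, Basel, 1998.

\bibitem{SpringClosed} D. Spring. \emph{Directed embeddings of closed manifolds.} Commun. Contemp. Math. 7 (2005), 707--725.

\bibitem{Thurston} W. Thurston. \emph{The theory of foliations of codimension greater than one.} Comment. Math. Helv. 49 (1974), 214--231.

\end{thebibliography}

\end{document}
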